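# Uniform bounds for skinning maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relative bounded image theorem of Brock, Bromberg, Canary and Minsky holds with constants depending only on the topology of the boundary. For a pared 3-manifold with incompressible boundary, the skinning length of a simple curve off the window is uniformly comparable to its length in the totally geodesic structure on an acylindrical piece. For acylindrical manifolds we bound the Teichmüller diameter of the skinning image in terms of the topology of the boundary, which proves a conjecture of Minsky.

## 1. Introduction

Thurston glued hyperbolic 3-manifolds along their boundaries by solving a fixed point problem for the skinning map. The size of the image of this map measures how far the geometry of one piece can be pushed by whatever is glued to it. We show that, away from the window, this size is controlled by the topology of the boundary, however complicated the interior may be.

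Let $(M,P)$ be a pared 3-manifold whose pared boundary $F=\partial_0(M,P)$ is incompressible. We follow the notation of Brock–Bromberg–Canary–Minsky [BBCM]. Each $X\in\mathcal T(F)$ is the conformal boundary of a unique geometrically finite structure on $(M,P)$. The cover associated to a component of $F$ has that component of $X$ at its top end. The invariants of the bottom ends of these covers form the *skinning image* $\sigma(X)$. The same recipe defines $\sigma(\rho)$ for every $\rho$ in the space $AH_0(M,P)$ of all hyperbolic structures on $(M,P)$.

Thurston's Bounded Image Theorem says that $\sigma$ has bounded image when $(M,P)$ is acylindrical; see Kent [Ke]. The main theorem of [BBCM] allows essential annuli. It concerns the part $\partial_{nw}(M,P)$ of $F$ that lies outside the window.

**Relative Bounded Image Theorem** [BBCM]. *For each closed curve $\alpha$ in $\partial_{nw}(M,P)$, the length $\ell_{\sigma(\rho)}(\alpha)$ is bounded above on $AH_0(M,P)$.*

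Both theorems rest on compactness, and their bounds depend on $M$ in an unspecified way. Minsky conjectured that in the acylindrical case the diameter of the image is bounded in terms of the topological type of $\partial M$ alone (see [BKM], [LZ]). Kent [Ke] bounded the diameter in terms of volume, and Kent–Minsky [KM] bounded it when the geodesic boundary has a deep collar. Bromberg–Kent–Minsky [BKM] proved the conjectured bound along thick Teichmüller rays, with a constant that also depends on the thickness. Luo–Zhang [LZ] proved it for reflection groups. In another direction, Lecuire–Ohshika [LO] proved Thurston's bounded image theorem for iterates, for a fixed manifold.

Each non-annular component $W$ of $\partial_{nw}(M,P)$ lies on an acylindrical piece of the characteristic decomposition. That piece has a unique hyperbolic metric with totally geodesic boundary and with cusps along its paring locus and frontier. Let $Z_W$ be the induced structure on $W$.

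**Theorem 1.1.** *Let $(M,P)$ be a pared 3-manifold with incompressible pared boundary. There is a constant $K$, depending only on the topological type of $\partial M$, with the following property. Let $\rho\in AH_0(M,P)$, and let $\alpha$ be an essential simple closed curve in a component $W$ of $\partial_{nw}(M,P)$.*

1. *If $\alpha$ is peripheral in $W$, then $\ell_{\sigma(\rho)}(\alpha)\le K$.*
2. *Otherwise, $K^{-1}\ell_{Z_W}(\alpha)\le \ell_{\sigma(\rho)}(\alpha)\le K\,\ell_{Z_W}(\alpha)$.*

Length bounds for finitely many simple curves confine a point of the Fricke space of $W$ to a compact set, so Theorem 1.1 contains the Relative Bounded Image Theorem. Lengths do not control twisting about short curves, but our argument does, and it proves Minsky's conjecture.

**Theorem 1.2.** *If $(M,P)$ is acylindrical, then the Teichmüller diameter of $\sigma(AH_0(M,P))$ is bounded by a constant depending only on the topological type of $\partial M$.*

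The proofs use two estimates that may be useful elsewhere.

**Decay of energy.** Theorem 3.1 shows that an infinitesimal deformation of one end of a geometrically finite manifold decays exponentially with the distance from that end. Here distance is measured along paths that avoid the rank one cusps. It can be exponentially larger than the hyperbolic distance.

**The derivative of the skinning map.** Theorem 4.1 shows that for acylindrical manifolds $\sigma$ is uniformly Lipschitz from the Weil–Petersson metric to the Teichmüller metric. The Lipschitz constant decays exponentially with the distance from $X$ to $\sigma(X)$ in the curve graph. There are versions for subsurfaces cut out by nodes, and for manifolds with windows.

**Summary of the proof.** Suppose first that $M$ is acylindrical with connected boundary. By the Lipschitz bound, pinching a short curve moves $\sigma$ a bounded distance. By induction on complexity, $\sigma$ has bounded oscillation on the locus where a given curve is pinched. So $\sigma$ is coarsely Lipschitz as a function on the curve graph, with a constant that decays away from the skinning surface.

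Now walk along a geodesic in the curve graph from $X$ to $\sigma(X)$. All but the last few steps together move $\sigma$ by at most $1$. Hence $\sigma(\sigma(X))$ is a bounded distance from $\sigma(X)$, and McMullen's uniform contraction places $\sigma(X)$ near the fixed point. When there is a window, contraction can fail on a subsurface. In that case a curve in the frame of the window takes over the role of the fixed point.

**Relationship to earlier work.** The plan of combining McMullen's contraction with geometric inflexibility, tested on a surface that stands in for the skinning surface, comes from [BKM]. Inflexibility is due to McMullen [Mc2], and its $L^2$ form to Brock–Bromberg [BB]. Bridgeman–Brock–Bromberg [BBB] used noded surfaces and relative contraction to obtain uniform volume bounds. Counting short loops to locate surfaces is a familiar device, used also in [BBCM]. The new ingredients are the decay along cusps, the treatment of thin skinning surfaces and of windows, and the induction over strata.

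**Consequences and questions.** By Bers' inequality, Theorem 1.1 gives $\ell_\rho(\alpha)\le 2K\ell_{Z_W}(\alpha)$ in case (2), a uniform form of Thurston's relative compactness theorem for boundary curves. Our constants are not explicit. They also depend on the number of boundary components, which those of Luo–Zhang do not. We do not know whether this dependence is necessary.

## 2. Background

Section 2.1 extends the skinning map to noded surfaces. Section 2.2 introduces the slices over which we induct, and collects the results that we quote.

A constant is *uniform*, and a quantity is *bounded*, if the constant or bound depends only on the topological type of $\partial M$. The letters $C,c$ denote positive uniform constants that may change from line to line. Unless we say otherwise, a *curve* in a surface is simple, essential and non-peripheral.

Essential annuli may be immersed. Each end lies in $F$ or in $P$, and annuli that can be homotoped into $\partial M$ are not essential. An end in $F$ of an essential annulus, simple or not, is a *window curve*. Essential annuli can be homotoped into the characteristic submanifold (see [BBCM, §2.2]). So a window curve cannot cross a simple closed curve of $\partial_{nw}(M,P)$, and cannot be non-peripheral in a component of $\partial_{nw}(M,P)$.

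### 2.1. Noded boundaries

The augmented Teichmüller space $\overline{\mathcal T}(F)$ is the Weil–Petersson completion of $\mathcal T(F)$. It is the union of the strata $\mathcal T_\tau=\mathcal T(F\smallsetminus\tau)$, one for each multicurve $\tau$ of nodes. The Weil–Petersson norm of a harmonic Beltrami differential is its $L^2$ norm $\|\mu\|_2$. A shortest curve on any component can be pinched along a path of bounded length. See [Wo] for these facts.

A component of $\tau$ is a *cutting curve* if an essential annulus joins it to $P\cup\tau$. If there are none, then adding annular neighborhoods of $\tau$ to $P$ gives a pared manifold.

In general, group these annuli and the components of $P$ according to the maximal abelian subgroup into which they are homotopic. By the characteristic submanifold theory, these subgroups are carried by disjoint solid or thickened tori, each meeting $\partial M$ exactly in the members of its group. Remove these tori and pare along their frontiers. As in [BBCM, §2.2], the result is a possibly disconnected pared manifold $(M_\tau,P_\tau)$ with incompressible pared boundary $F\smallsetminus\tau$. Thus each $X\in\mathcal T_\tau$ is the conformal boundary of a unique geometrically finite structure $N_X$ on $(M_\tau,P_\tau)$, with holonomy $\rho_X$.

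A subsurface $T$ is *isolated at $X$* if it is a component of $F\smallsetminus\tau'$ for some $\tau'\subset\tau$. Suppose that $T$ has no cutting curve in its interior. Then $T$ lies on one component $\mathbb H^3/\Gamma$ of $N_X$, and $H_T=\rho_X(\pi_1T)$ is a geometrically finite surface group. The *top* components of $\Omega(H_T)$ uniformize $X|_T$, and they are also components of $\Omega(\Gamma)$. The remaining *bottom* components uniformize a noded surface $\sigma_T(X)$.

For general $T$, we cut along the cutting curves, apply this definition to each part, and declare the cutting curves to be nodes. In all cases the nodes of $\sigma_T(X)$ are the curves of $T$ joined to $P\cup\tau$ by essential annuli. Letting $T$ range over the components of $F$ defines $\sigma(X)$. We identify the Teichmüller spaces of a surface and of its mirror image.

**Lemma 2.1.** *Let $\rho_k$ be discrete faithful representations of a group $G_0$ whose restrictions to a subgroup $G$ converge to $\rho$. Let $\Omega_k$ be simply connected components of $\Omega(\rho_k(G_0))$, with stabilizers $\rho_k(\pi_1U)$, whose quotients converge in $\overline{\mathcal T}(U)$. Let $U'$ be a component of the limit with $\pi_1U'\subset G$. Then $\Omega(\rho(G))$ has a component with stabilizer $\rho(\pi_1U')$ whose quotient is $U'$, as a marked oriented Riemann surface.*

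*Proof.* Choose Riemann maps $f_k:\mathbb H^2\to\Omega_k$ so that the Fuchsian representations of $\pi_1U'$ converge. The $f_k$ omit the loxodromic fixed points of $\rho_k(G)$, so a subsequence converges to an equivariant map $f$. This map is nonconstant, and hence univalent. By Hurwitz's theorem its image misses the loxodromic fixed points of $\rho(G)$, so it lies in $\Omega(\rho(G))$. The image is simply connected with quotient of finite type, so it is a whole component.

An element of $G$ preserving this component has a power in $\pi_1U'$. It also preserves $\Omega_k$ for large $k$, so it lies in $\pi_1U$. Hence it lies in $\pi_1U'$. ∎

The next lemma is a form of the classical pinching theorem of Abikoff, Maskit and Ohshika.

**Lemma 2.2.** *If $X_k\in\mathcal T_\tau$ converge to $X\in\mathcal T_{\tau'}$, then on each component $(M',P')$ of $(M_{\tau'},P_{\tau'})$ the representations $\rho_{X_k}$ converge to $\rho_X$, up to conjugacy.*

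*Proof.* Choose a pants decomposition $\Pi$ of $\partial_0(M',P')$ with no cutting curves; any sufficiently complicated one will do. Then $(M',P'\cup\Pi)$ is acylindrical. By Bers' inequality, the lengths of $P'\cup\Pi$ under $\rho_{X_k}$ stay bounded. For an acylindrical pared manifold, such a length bound confines discrete faithful representations to a compact set [Th, Theorem 3.1]. Let $\rho$ be the limit of a subsequence.

By Lemma 2.1, the conformal boundary of $N_\rho$ contains every component of $X$ that lies on $M'$. These have total Euler characteristic $2\chi(M')$, so they account for the whole pared boundary of a relative compact core. Hence $\rho$ is geometrically finite, and the homotopy equivalence from $M'$ to the core can be taken to be an orientation-preserving homeomorphism on the boundary. By Waldhausen's theorem it is homotopic to a homeomorphism. Uniqueness in the Bers parametrization gives $\rho=\rho_X$. ∎

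### 2.2. Slices

Let $W$ be isolated at $X^0$, and not a pair of pants. The *slice* $\mathcal S\cong\overline{\mathcal T}(W)$ consists of the points at which $W$ is isolated and which agree with $X^0$ outside $W$. Let $\tau_0$ consist of the nodes of $X^0$ that are not in the interior of $W$. Let $(M',P')$ be the component of $(M_{\tau_0},P_{\tau_0})$ containing $W$. The slice, and also $W$, is of one of three types.

- It is *acylindrical* if no essential annulus in $(M',P')$ joins $W$ to $W\cup P'$. Then $\sigma_W(X)\in\mathcal T(W)$ for all $X\in\mathcal S$.
- It is *twisted* if $(M',P')$ is a twisted interval bundle with pared boundary $W$.
- Otherwise it is *framed*. Then the characteristic submanifold of $(M',P')$ meets $W$ in a proper subsurface with a non-peripheral boundary curve $b$. No essential annulus of $(M',P')$ has an end that crosses $b$.

Let $d_W$ denote distance in the curve graph of $W$. In this notation a noded surface stands for one of its shortest curves in $W$, with nodes having length zero. The resulting map from $\mathcal T(W)$ to the curve graph is coarsely Lipschitz for the Teichmüller metric [MM]. The *depth* of $W$ at $X$ is
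$$j_W(X)=d_W(X,\sigma_W(X)),$$
except that we put $j_W=\infty$ when $W$ is twisted.

We quote four results. The first is McMullen's [Mc1]; the uniform relative form is [BBB, Theorem 3.7], and see also [BKM].

**Theorem 2.3.** *On an acylindrical slice, $\sigma_W:\mathcal T(W)\to\mathcal T(W)$ is $\lambda$-Lipschitz for the Teichmüller metric, where $\lambda<1$ depends only on the topology of $W$.*

The second is Thurston's [Th, Theorem 1.3]. For the dependence of the constant see [BMNS, Appendix].

**Theorem 2.4.** *Throughout $AH(M',P')$, the boundary curves of the window have length bounded by a constant depending only on the topological type of $\partial M'$.*

**Theorem 2.5** [BBCM2, Theorem 1.2]. *For all large $L$, the curves of length at most $L$ in a Kleinian surface group with surface $W$ lie within Hausdorff distance $D(W,L)$ of a geodesic in the curve graph joining the two end invariants.*

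The last is a standard consequence of the bilipschitz model theorem [BCM], since every point of the model lies in a tube or near a split-level surface (see [BBCM2, §2]).

**Theorem 2.6.** *Given $W$ and $\epsilon$, there is $L$ with the following property. In the convex core of a Kleinian surface group with surface $W$, every point outside the $\epsilon$-cusps of $\partial W$ lies on a loop of length at most $L$ that represents a curve of $W$.*

**Corollary 2.7.** *On a framed slice, $j_W(X)\ge d_W(X,b)-C$.*

*Proof.* If $W$ contains a cutting curve of $X$, then this node does not cross $b$, and $d_W(X,b)$ is bounded. Otherwise $\rho_X\in AH(M',P')$. By Theorems 2.4 and 2.5, $b$ lies near a geodesic from $X$ to $\sigma_W(X)$. ∎

## 3. Decay of energy

In this section we measure an infinitesimal deformation on a region by the least $L^2$ norm of a form representing it there. We show that this quantity decays away from the ends being deformed, and that it controls the motion of skinning surfaces.

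Let $N=\mathbb H^3/\Gamma$ be a component of some $N_X$. Let $\mu$ be a bounded Beltrami differential on its conformal boundary, lifted to $\widehat{\mathbb C}$. Choose a continuous vector field $\mathbf v$ on $\widehat{\mathbb C}$ with $\bar\partial\mathbf v=\mu$. Regard $\mathfrak g=\mathfrak{sl}_2\mathbb C$ as the holomorphic vector fields on $\widehat{\mathbb C}$. Then $\zeta(g)=\mathbf v-g_*\mathbf v$ is a $\mathfrak g$-valued cocycle on $\Gamma$.

Each $x\in\mathbb H^3$ determines a round metric on the sphere, a visual measure $m_x$, and an $L^2$ norm $|\cdot|_x$ on $\mathfrak g$. These norms give the standard metric on the flat bundle $E=(\mathbb H^3\times\mathfrak g)/\Gamma$. A *potential* is a locally $H^1$ map $s:\mathbb H^3\to\mathfrak g$ with
$$s(gx)=g_*s(x)+\zeta(g)\qquad(g\in\Gamma).$$
Its differential is a closed $E$-valued form on $N$. The *energy* of $U\subset N$ is
$$\operatorname{En}(U)=\inf_s\int_U|ds|^2,$$
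where the infimum is over all potentials.

Let $\mathcal E$ be the union of those components of the complement of the convex core that face components on which $\mu\neq0$. Let $\mathcal E_r$ be the part of $\mathcal E$ at distance more than $r$ from the convex core.

**Theorem 3.1.**

1. *For each $r\geq 1$ we have $\operatorname{En}(N\smallsetminus\mathcal E_r)\le C(r)\|\mu\|_2^2$.*
2. *Let $N^0$ be the complement of the rank one $\epsilon$-cusps, and let $U\subset N^0$. If every path in $N^0$ from $U$ to $\mathcal E$ has length at least $\Delta>0$, then $\operatorname{En}(U)\le Ce^{-c\Delta}\|\mu\|_2^2$. Here $C$ and $c$ depend only on $\epsilon$.*

The idea is to cut off a potential and correct the error using the Weitzenböck formula. Along a rank one cusp we first change the potential so that cutting it off produces no error deep in the cusp.

### 3.1. Proof of the decay estimate

**Lemma 3.2.** *Let $s$ be a potential, and let $\chi$ be a locally Lipschitz function on $N$ that equals $1$ on $U$. If $\chi\,ds\in L^2$, then $\operatorname{En}(U)\le C\|d\chi\wedge ds\|_{L^2}^2$.*

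*Proof.* The Weitzenböck formula of Weil and Matsushima–Murakami gives
$$\|\eta\|^2\le C\big(\|d\eta\|^2+\|d^*\eta\|^2\big)$$
for compactly supported $E$-valued forms of degree $0$ or $1$, with an absolute constant (see [HK, §1]). Since $N$ is complete, this holds whenever $\eta$, $d\eta$ and $d^*\eta$ lie in $L^2$.

In degree $0$ it shows that $d$ has closed range on $L^2$ sections. Let $du$ be the projection of $\chi\,ds$ to this range. Then $\eta=\chi\,ds-du$ is coclosed, so $\|\eta\|\le C\|d\chi\wedge ds\|$. On $U$, the form $\eta$ is the differential of the potential $s-u$. ∎

*Proof of Theorem 3.1(1).* Let $s_0(x)$ be the orthogonal projection of $\mathbf v$ to $\mathfrak g$ in $L^2(m_x)$. This is a smooth potential. The derivative $ds_0(x)$ is given by integrating $\mathbf v$ against a smooth kernel that annihilates $\mathfrak g$. By the Cauchy integral formula, the distance from $\mathbf v$ to $\mathfrak g$ in $L^1(m_x)$ is at most $C\int|\mu|\,dm_x$. Hence
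$$|ds_0(x)|\le C\int|\mu|\,dm_x .\tag{3.1}$$

Thus $ds_0$ is bounded, and neighborhoods of the convex core have finite volume. In an end not contained in $\mathcal E$, the right side of (3.1) is $O(e^{-2d})$ at distance $d$ from the core, while volume grows like $e^{2d}$. So $ds_0$ is square integrable on $N\smallsetminus\mathcal E_{r+1}$.

Let $A$ be the set of points at distance between $r$ and $r+1$ from the convex core. By Lemma 3.2 it suffices to bound $\int_A|ds_0|^2$. By (3.1), Cauchy–Schwarz and unfolding, it suffices to show that the measure $\int_{\tilde A}m_x\,dx$ is at most $C(r)$ times hyperbolic area on $\Omega(\Gamma)$.

Fix a point of $\Omega(\Gamma)$ and move it to $\infty$. Arrange that the limit set lies in the closed unit disc and contains both $0$ and a point of the unit circle. In the coordinate $1/z$, the hyperbolic density at our point is at least $1/2$, by Koebe's theorem. The density of $m_{(z,t)}$ there is $t^2/\pi$. So we must bound
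$$\int_{\tilde A}t^2\,\frac{dA(z)\,dt}{t^3}=\int dA(z)\int_{(z,t)\in\tilde A}\frac{dt}{t}.$$
The set $\tilde A$ lies over a disc of radius $C(r)$. Along a geodesic, the hyperbolic sine $f$ of the distance to a convex set satisfies $f''\ge f$. So each geodesic meets $\tilde A$ in a set of bounded length, and this bounds the inner integral. ∎

*Proof of Theorem 3.1(2).* Give each rank one cusp coordinates $(x,y,t)$, with $x\in\mathbb R/\mathbb Z$, $y\in\mathbb R$ and $t\ge t_0$, and metric $(dx^2+dy^2+dt^2)/t^2$. Here $t_0$ depends only on $\epsilon$. Call $\{t\ge 2t_0\}$ the *deep part*.

We first put a potential $s$ into a standard form. The cusp generator stays parabolic, so $\zeta$ is a coboundary on the cusp group. After subtracting a constant, we may treat $s$ as a section of $E$ over the cusp. The flat sections are the multiples of the translation field $\mathbf n$, whose norm is a constant times $1/t$.

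The blocks $B_i=\{|y-i|\le1,\ t\le 2t_0\}$ are all isometric. The Poincaré inequality gives numbers $f_i$ with
$$\|s-f_i\mathbf n\|_{L^2(B_i)}\le C\|ds\|_{L^2(B_i)}.$$
Consecutive blocks overlap, so this also bounds $|f_{i+1}-f_i|$. Let $f(y)$ interpolate the $f_i$ linearly. Define a potential $\hat s$ to be $s$ on $N^0$ and $f(y)\mathbf n$ on the deep part, interpolating by a cutoff in $t$.

In the deep part, $d\hat s=f'(y)\,dy\otimes\mathbf n$ has norm comparable to $|f'(y)|$. Since $\int t^{-3}dt$ converges, we get
$$\int_{\{i\le y\le i+1\}}|d\hat s|^2\le C\int_{B_i\cup B_{i+1}}|ds|^2,\tag{3.2}$$
where the left side includes the deep part.

Next let $\varphi$ be the distance from $U$ in the path metric of $N^0$. Extend it over each cusp by putting $\varphi(x,y,t)=\varphi(0,y,t_0)$ in the deep part and interpolating linearly in $t$. Then $\varphi$ has bounded gradient outside the deep parts, and bounded oscillation on each set $\{i\le y\le i+1\}$. If a point of a cusp lies outside the convex core, then so does the vertical segment below it. Hence $\varphi\ge\Delta-C$ on $\mathcal E$. Put $a(k)=\operatorname{En}(\{\varphi<k\})$. Part (1) gives $a(\Delta-C)\le C\|\mu\|_2^2$.

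Fix a large constant $w$, and let $s$ be a potential with $ds$ square integrable on $\{\varphi<k+w\}$. Let $\chi$ be a Lipschitz function of $\varphi$ that equals $1$ for $\varphi\le k+w/3$ and $0$ for $\varphi\ge k+2w/3$. In the deep parts both $d\chi$ and $d\hat s$ are multiples of $dy$, so $d\chi\wedge d\hat s=0$ there. Lemma 3.2, applied to $\hat s$, and (3.2) give
$$a(k)\le C\int_{\{k\le\varphi<k+w\}}|ds|^2 .$$
Add $C$ times the inequality $a(k)\le\int_{\{\varphi<k\}}|ds|^2$, and take the infimum over $s$. This is the usual hole-filling argument, and it gives
$$a(k)\le\frac{C}{1+C}\,a(k+w).$$
Iterating proves the theorem, since $U\subset\{\varphi<1\}$. (For bounded $\Delta$, part (1) already suffices.) ∎

### 3.2. From energy to conformal structures

Let $T$ be isolated at $X$, contain no cutting curve, and lie on $N$. Let $D$ be a bottom component of $\Omega(H_T)$, with stabilizer $H$, and put $Y=D/H$. The derivative of $Y$ under our deformation is the class of $\mu|_D$.

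Fix a small $\epsilon_0$. The components of $\{\operatorname{inj}_Y<\epsilon_0\}$ are *collars* and *cusps*. Let $Y^0$ be the complement of the cusps, and let $D^0$ be its preimage in $D$. Put $\iota=\operatorname{inj}_Y/\epsilon_0$ on the collars and $\iota=1$ elsewhere.

For $z\in D$, let $p_0(z)$ be the nearest point to $z$ on the convex hull of $\partial D$. Let $p_1(z)$ be the point at distance $\log(1/\iota(z))$ from $p_0(z)$ on the ray to $z$. Both maps are $H$-equivariant.

Use coordinates with $\infty\in\partial D$, and let $\delta(z)$ be the Euclidean distance from $z$ to $\partial D$. Then $p_0(z)$ and $p_1(z)$ are at bounded distance from $(z,\delta(z))$ and $(z,\iota(z)\delta(z))$ respectively. By Koebe's theorem, the hyperbolic metric of $D$ is comparable to $|dz|/\delta(z)$.

**Lemma 3.3.** *The points $p_1(z)$, for $z\in D^0$, project to uniformly thick points of $N$. If $z$ lies over a collar with core $\gamma$, then $\gamma$ moves the point of $[p_0(z),p_1(z)]$ at distance $u$ from $p_1(z)$ by at most $Ce^{-u}$.*

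*Proof.* Where $\iota$ is bounded below, two non-commuting elements of $H$ move $z$, and hence $p_1(z)$, a bounded distance. The Margulis lemma then gives thickness.

Over a collar, the Koebe distortion theorem shows that $\gamma$ is within $C\iota$ of the identity as seen from $p_0(z)$. It also shows that $\gamma$ moves $z$ a Euclidean distance comparable to $\iota\delta$. This gives the second claim.

Suppose now that $\iota(z)\le c_1$, for a small uniform $c_1$. Then the displacement of $\gamma$ at $p_1(z)$ lies between two positive uniform constants, and is much larger than the translation length of $\gamma$. So the distance from $p_1(z)$ to the axis of $\gamma$ is independent of $z$ up to a bounded error. If $\gamma$ is parabolic, the same holds for the horospherical height.

If $p_1(z)$ lay very deep in a Margulis region of $\Gamma$, then $\gamma$ would preserve that region. The points $p_1(z')$ over the same collar with $\iota(z')=c_1$ would then lie deep in it too. This contradicts the first paragraph. ∎

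**Lemma 3.4.** *Choose any set of collars and call them lowered. Put $p=p_1$ over the lowered collars and $p=p_0$ elsewhere. For every potential $s$, the class of $\mu|_D$ contains a Beltrami differential $\nu$ that vanishes on the cusps and satisfies*
$$|\nu(z)|^2\le C\int_{B(p(z),r_0)}|ds|^2 .$$
*Here $r_0$ is uniform, and the ball is taken in $\mathbb H^3$.*

*Proof.* Divide the hyperbolic length element of $D$ by $\iota$ over the lowered collars, and call the resulting metric $\hat g$. Since $\log\iota$ is Lipschitz, the $\hat g$-balls of a small uniform radius are uniformly bilipschitz to Euclidean discs. The map $p$ sends them to sets of bounded diameter.

Average $s$ over the unit ball about $p(z')$. Then average the result over $z'$ against a Lipschitz bump function centered at $z$, defined using $\hat g$. We obtain a locally Lipschitz map $\bar s:D\to\mathfrak g$ with $\bar s(hz)=h_*\bar s(z)+\zeta(h)$ for $h\in H$. Measure $d\bar s(z)$ using $\hat g$ and $|\cdot|_{p(z)}$. By the Poincaré inequality, its square is bounded by the right side of the asserted estimate.

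Next we make $\bar s$ constant over each lifted cusp. Let $z$ lie on its boundary, and let $h$ generate its stabilizer. As seen from $p(z)$, the element $h$ ranges over a compact set of nontrivial parabolics. So $h_*-1$ has a bounded right inverse on its image. This image contains $\zeta(h)$, and hence $\bar s(hz)-\bar s(z)$. Therefore there is $a\in\mathfrak g$ with
$$h_*a+\zeta(h)=a,\qquad |a-\bar s(z)|_{p(z)}\le C|\bar s(hz)-\bar s(z)|_{p(z)} .$$
Interpolate from $\bar s$ to $a$ just outside the cusp. The bound on $d\bar s$ persists after enlarging $r_0$.

Let $\mathbf v'(z)$ be the value at $z$ of the holomorphic vector field $\bar s(z)$, and put $\nu=\bar\partial\mathbf v'$. An element of $\mathfrak g$ with unit norm at $p(z)$ has bounded $\hat g$-length at $z$. So $|\nu|\le C|d\bar s|$, which is the estimate.

Finally, $\mathbf v-\mathbf v'$ is $H$-invariant. Over a cusp with generator $w\mapsto w+1$ it equals $\mathbf v-a$, which is $O(|w|^2)$. Integrable holomorphic quadratic differentials on $Y$ decay exponentially there. By Stokes' theorem they all pair to zero with $\mu|_D-\nu$. ∎

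## 4. The derivative of the skinning map

We now apply the energy estimates to skinning maps. All derivatives are taken along strata.

**Theorem 4.1.** *There is a uniform $c_0>0$ with the following property. Let $W$ be isolated at $X$, and let $\mu$ be a harmonic Beltrami differential on $X$ that vanishes outside $W$.*

1. *Suppose that $T\supset W$ is isolated and acylindrical at $X$, or that $(M,P)$ is acylindrical and $T$ is a component of $F$. Then the Teichmüller norm of $d\sigma_T(\mu)$ is at most $Ce^{-c_0j_W(X)}\|\mu\|_2$.*
2. *Let $\alpha$ be as in Theorem 1.1, and put $\ell(X)=\ell_{\sigma(X)}(\alpha)$. If $\alpha$ is peripheral in its component of $\partial_{nw}(M,P)$, assume that $\ell(X)\ge1$. Then $|d\log\ell(\mu)|\le Ce^{-c_0j_W(X)}\|\mu\|_2$.*

The main point is geometric. When $W$ is deep, a long product region lies below its ends, and the points $p_1(z)$ cannot climb far into it.

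We fix notation for the proof. In case (2), let $T$ be the component containing $\alpha$ of the complement in $F$ of the cutting curves. Let $N=\mathbb H^3/\Gamma$ be the component of $N_X$ on which $T$ lies. Let $D$ be the only bottom component of $\Omega(H_T)$ in case (1), and the one whose quotient contains $\alpha$ in case (2). We use the notation of Section 3.2.

If $W$ contains a cutting curve and is not twisted, then $j_W(X)\le1$. In that case we split $\mu$ into its restrictions to the components of $X$ and treat them separately. If $W$ does not lie on $N$, the derivative vanishes. This covers twisted $W$, which cannot occur in case (1) and cannot contain $\alpha$ in case (2). So we assume that $W$ lies on $N$, is not twisted, and contains no cutting curve. Then $W$ is contained in $T$ or disjoint from it.

Let $\tilde T$ be the lift of $T$ stabilized by $H_T$. Call a lift of $W$ *foreign* if it is not contained in $\tilde T$. A non-peripheral element of $H_T$ that stabilizes a foreign lift is joined to $W$ by an essential annulus. In case (1) there is no such element. In case (2) such an element is a window curve, so it is not a power of a curve of $Y$ crossing $\alpha$. In both cases:

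$$\text{the stabilizer of a foreign lift meets $H$ in a subgroup of infinite index.}\tag{4.1}$$

### 4.1. Depth and distance

By Lemma 3.3 we may fix a uniform $\epsilon$ such that the $r_0$-neighborhood of $p_1(D^0)$ projects into $N^0$.

**Lemma 4.2.** *Every path in $N^0$ from an end facing $W$ to the projection of $p_1(D^0)$ has length at least $c\,j_W(X)-C$.*

*Proof.* Lift the path so that it ends at a point $p_1(z)$. It begins over a top component of $\Omega(H')$, where $H'$ is the stabilizer of some lift $\tilde W$. Let $\mathcal H$ be the convex hull of the limit set of $H'$. Its complement has a *top side* and a *bottom side*. The top side is disjoint from the convex hull of the limit set of $\Gamma$.

Take $L$ as in Theorem 2.6, enlarged as needed below. Choose $\epsilon'$ so small that an element moving a point within distance $1$ of an $\epsilon'$-Margulis region of $\Gamma$ by at most $L$ must preserve that region.

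Call a path *admissible* if it avoids the $\epsilon$-horoballs of the peripheral elements of $H'$. A path that enters them only to bounded depth can be made admissible at the cost of a bounded factor in length. The *electric length* of an admissible path is its length outside the $\epsilon'$-Margulis regions. Let $d_e$ be the resulting $H'$-invariant pseudo-distance. Our lifted path is admissible, so the lemma follows from two claims.

*Claim 1. The electric distance from the top side to the bottom side is at least $c\,j_W(X)-C$.*

By Theorem 2.5 there are at least $c\,j_W(X)-C$ curves $\gamma_i$ in $W$ that have bounded length in $\mathbb H^3/H'$ and are pairwise far apart in the curve graph. We may discard the parabolic ones, which lie near the ends of the geodesic. Realize each $\gamma_i$ by a pleated surface. This surface lies in $\mathcal H/H'$ and separates top from bottom.

An admissible path from top to bottom therefore meets each of these surfaces, at a point that is not deep in a cusp of the surface. That point lies on a loop of length at most $L$ in the surface, representing a curve $\gamma_i'$. Since $d_W(\gamma_i,\gamma_i')$ is bounded, the curves $\gamma_i'$ are distinct.

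A path of electric length $l$ is covered by at most $C(l+1)$ sets, each of which is either a unit ball centered in the thick part or the unit neighborhood of a Margulis region. A ball of the first kind accounts for boundedly many $\gamma_i'$, by a volume count. A Margulis region accounts for at most one, because its stabilizer meets $H'$ in a cyclic group. This proves the claim.

*Claim 2. The point $p_1(z)$ is at bounded electric distance from the bottom side.*

If $\tilde W\subset\tilde T$, then $D$ lies in a bottom component of $\Omega(H')$. So $p_1(z)$ is in the closure of the bottom side. Assume from now on that $\tilde W$ is foreign.

No core $\gamma\in H$ of a collar is peripheral in $H'$. Otherwise $\gamma$ would be parabolic. It is not peripheral in $Y$, so it would be a node of $X$ in $T$. Both components of $\Omega(\Gamma)$ adjacent to its cusp would then be top components for $H_T$. One of them belongs to $\tilde W$, so $\tilde W$ would not be foreign.

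Fix $x=p_0(z_0)$, with $z_0$ in the thick part. The surface $Y^0$ has bounded diameter once the deep parts of its collars are given length zero. By Lemma 3.3 and the previous paragraph, two things follow:

- every point of $p_1(D^0)$ is at bounded electric distance from the orbit $Hx$;
- $H$ has generators $h_i$ such that $d_e(hx,hh_ix)$ is bounded for all $h\in H$.

So it suffices to bound the electric distance from each $hx$ to the bottom side.

The point $hx$ is thick and is not on the top side. If it lies in $\mathcal H$, then Theorem 2.6 gives an element $k_h\in H'$, representing a curve of $W$, that moves it by at most $L$. Call $h$ *high* if $hx\in\mathcal H$ and $k_h$ stabilizes no lift of $W$ other than $\tilde W$.

The number $m$ of elements of $\Gamma$ that move $x$ by at most $L$ is bounded, and $h^{-1}k_hh$ is one of them. Suppose that $h$ and $g$ are high and that $h^{-1}k_hh=g^{-1}k_gg$. Then $k_g$ stabilizes $gh^{-1}\tilde W$, so $gh^{-1}\in H'$. Thus the high elements lie in at most $m$ cosets $H'h$. By (4.1), the Schreier graph of $H\cap H'$ in $H$ is infinite. Hence every element of $H$ is within word distance $m$ of one that is not high.

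If $h$ is not high, then either $hx$ is on the bottom side, or $k_h$ is an end of an essential annulus from $W$ to $W$. In the second case $W$ is framed and $k_h$ does not cross $b$. By Theorem 2.4, $b$ is represented by a loop of bounded length in $\mathbb H^3/H'$. Fix one, and let $B\subset\mathbb H^3$ be its preimage.

Take a pleated surface realizing $k_h$ and $b$, noded at either curve if it is parabolic. Outside the cusps of $\partial W$ it has bounded electric diameter. A loop of bounded length is at bounded electric distance from its geodesic or its Margulis region. So $hx$ is at bounded electric distance from $B$.

We have shown that there is a uniform $R$ such that each $hx$ is within electric distance $R$ of the bottom side or of $B$. Some $hx$ is on the bottom side, by (4.1), because the thick part of $\mathcal H/H'$ is compact. The Cayley graph of $H$ is connected. So either every $hx$ is within $R$ of the bottom side, or $B$ comes within $2R+C$ of the bottom side. Since $B/H'$ has bounded diameter, the claim follows in both cases. ∎

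### 4.2. Proof of Theorem 4.1

Suppose first that $j_W(X)$ exceeds a large uniform constant. Lower all the collars, and let $U$ be the projection of the $r_0$-neighborhood of $p_1(D^0)$. By Lemma 4.2 and Theorem 3.1(2),
$$\operatorname{En}(U)\le Ce^{-c\,j_W(X)}\|\mu\|_2^2 .$$
By Lemma 3.3, the balls $B(p_1(z),r_0)$ map to $N$ with bounded multiplicity. Lemma 3.4 therefore bounds the Teichmüller norm of the derivative of $Y$ by $Ce^{-c_0j_W(X)}\|\mu\|_2$. This proves (1). It also proves (2), since logarithms of lengths are Lipschitz for the Teichmüller metric.

It remains to prove both estimates without the exponential factor. Call a collar *exposed* if its core stabilizes a foreign lift of $W$. Lower exactly the collars that are not exposed.

We claim that, for a uniform $r$, no point $p(z)$ with $z\in D^0$ projects into $\mathcal E_r$. The points $p_0(z)$ project into the convex core. Suppose that $p_1(z)$ projects far into $\mathcal E$. The core $\gamma$ of its collar moves it a bounded distance, so $\gamma$ preserves the component of $\Omega(\Gamma)$ that it faces. This is not a top component for $H_T$, since $p_1(z)$ lies over $D$. So the collar is exposed, and the claim follows.

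Apply Theorem 3.1(1), with $r+r_0$ in place of $r$, and Lemma 3.4. Away from the exposed collars the points $p(z)$ are thick, so $|\nu|\le C\|\mu\|_2$ there. In case (1) there are no exposed collars, and we are done.

Over an exposed collar, $p_0(z)$ is at distance $\log(1/\iota)$ from the thick point $p_1(z)$. By a volume count, $B(p_0(z),r_0)$ maps to $N$ with multiplicity at most $C\iota^{-2}$. Hence
$$|\nu|\le C\|\mu\|_2/\iota\quad\text{on the exposed collars.}$$

The core of an exposed collar is a window curve, so it does not cross $\alpha$. By our hypotheses it is not equal to $\alpha$. Thus the simple geodesic $\alpha$ misses these collars.

Gardiner's formula gives $d\ell$ as the pairing with a Poincaré series. Each term has pointwise norm $\cosh^{-2}d(z,\tilde\alpha)$, which is at most $C\int_{\tilde\alpha}e^{-2d(x,z)}dx$. Therefore
$$|d\ell(\mu)|\le C\int_\alpha\int_Y G(x,z)\,|\nu(z)|\,dA(z)\,dx,\qquad G(x,z)=\sum_{h\in H}e^{-2d(hx,z)},$$
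with distances measured in the hyperbolic metric of $D$. Note that $\int_YG(x,z)\,dA(z)$ is an absolute constant.

Let $z$ lie at depth $t$ in an exposed collar, so that $\iota(z)$ is comparable to $e^{-t}$. Let $x\in\alpha$ lie at depth $t'\ge0$ in the thin part of $Y$. The orbit of $x$ stays at distance at least $t+t'$ from $z$, and it has at most $Ce^{t'}$ points in any unit disc. So
$$G(x,z)\le Ce^{t'}e^{-(t+t')}\le C\iota(z).$$
Since $Y$ has bounded area, the inner integral is at most $C\|\mu\|_2$. This proves (2). ∎

### 4.3. Passing between strata

**Lemma 4.3.** *Let $X_t$ be a smooth path of finite Weil–Petersson length in a stratum, converging to $X\in\overline{\mathcal T}(F)$. If $T$ is isolated along the path, then $\sigma_T(X_t)\to\sigma_T(X)$.*

*Proof.* We may assume that $T$ contains no cutting curve of $X_t$. In this proof constants may depend on $M$.

For each component $Y=D/H$ of $\sigma_T(X_t)$, apply Lemma 3.4 with no collars lowered, and integrate over $Y$. The set of $z\in D$ with $p_0(z)$ in a given ball of radius $r_0$ has bounded area. Hence
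$$\|\nu\|_2^2\le C\int_{\mathcal N}|ds|^2,$$
where $\mathcal N\subset\mathbb H^3/H$ is the $r_0$-neighborhood of $p_0(Y^0)$.

The map $\mathcal N\to N$ has bounded multiplicity. Indeed, the preimages of a thick point lie in boundedly many balls of bounded radius, and a volume count applies. The preimages of a very thin point lie near collars. A collar with core $\gamma$ contributes at most the index of $\langle\gamma\rangle$ in its centralizer. This centralizer is cyclic, since a curve homotopic into a rank two cusp would be a node of $\sigma_T(X_t)$. The index is bounded in terms of the characteristic submanifold of $M$.

Theorem 3.1(1) now shows that $\sigma_T(X_t)$ has finite Weil–Petersson length. So it converges to some $Y_\infty\in\overline{\mathcal T}(T)$.

Every cutting curve $v\subset T$ of $X$ is a node of $Y_\infty$. Either it is already a node of $\sigma_T(X_t)$, or an essential annulus joins it to a curve $v'$ with $\ell_{X_t}(v')\to0$. In the second case $v$ stabilizes a component of $\Omega(\Gamma)$ that carries $v'$ and lies inside a bottom component for $H_T$. The Schwarz lemma then gives $\ell_{\sigma_T(X_t)}(v)\le\ell_{X_t}(v')$.

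So each component of $Y_\infty$ lies in a component $T'$ of the complement in $T$ of the cutting curves of $X$. By Lemmas 2.2 and 2.1, it is the quotient of a component of $\Omega(\rho_X(\pi_1T'))$. Its orientation shows that this is a bottom component. Hence $Y_\infty=\sigma_T(X)$. ∎

## 5. Proof of the main theorems

We now join any two points of a slice by a path along which the bounds of Theorem 4.1 have bounded integral.

### 5.1. Paths of bounded cost

By a *path* we mean a finite concatenation of smooth paths of finite Weil–Petersson length, each of which lies in one stratum apart from its endpoints. Let $X_t$ be a path in a slice for $W$. Let $J_t$ be the largest depth $j_{W'}(X_t)$ of a subsurface $W'\subset W$ that is isolated at $X_t$ and supports $\dot X_t$. For $\kappa>0$ put
$$\operatorname{cost}_\kappa=\int e^{-\kappa J_t}\,\|\dot X_t\|_2\,dt .$$

By Theorem 4.1 and Lemma 4.3, along a path in an acylindrical slice $\sigma_W$ moves a Teichmüller distance at most $C\operatorname{cost}_{c_0}$. Also, since $J_t\ge j_W(X_t)$,
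$$j_W\ge j\ \text{ along the path}\quad\Longrightarrow\quad\operatorname{cost}_\kappa\le e^{-\kappa j/2}\operatorname{cost}_{\kappa/2}.\tag{5.1}$$

**Proposition 5.1.** *For each $\kappa>0$, any two points of a slice $\mathcal S$ are joined by a path in $\mathcal S$ with $\operatorname{cost}_\kappa\le C(\kappa)$.*

*Proof.* We induct on the complexity of $W$, proving the statement for all $\kappa$ at once. In a twisted slice every path has cost zero, so assume that $\mathcal S$ is acylindrical or framed. For a curve $v$ in $W$, let $\mathcal S_v\subset\mathcal S$ be the locus where $v$ is a node. Every point of $\mathcal S$ is joined by a path of bounded length to $\mathcal S_v$, where $v$ is its shortest curve.

*Step 1: Neighboring curves.* Suppose that $d_W(v,v')\le1$. We claim that any point of $\mathcal S_v$ is joined to any point of $\mathcal S_{v'}$ by a path with $\operatorname{cost}_\kappa\le C(\kappa)$, along which $d_W(X_t,v)\le C$.

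If $W$ is a one-holed torus or a four-holed sphere, then these loci are points. We use the Weil–Petersson geodesic between them. There are only finitely many such geodesics up to the mapping class group, so the claim holds.

Otherwise $\mathcal S_v$ and $\mathcal S_{v'}$ intersect. Each is a product of at most two slices of smaller complexity. Apply the inductive hypothesis to one factor at a time, passing through a point of the intersection. Regarding a path in a smaller slice as a path in $\mathcal S$ does not increase its cost. This proves the claim.

*Step 2: If $\mathcal S$ is acylindrical, then $\sigma_W(\mathcal S)$ has bounded Teichmüller diameter.*

It suffices to consider $X\in\mathcal S_v$. Put $Y=\sigma_W(X)$, and let $v_0$ be a shortest curve on $Y$. Take a geodesic $v_0,\dots,v_m=v$ in the curve graph. Choose $X_i\in\mathcal S_{v_i}$ with $X_m=X$, and put $Y_i=\sigma_W(X_i)$. Join $X_i$ to $X_{i-1}$ as in Step 1, with $\kappa=c_0/2$. Along each of these paths $\sigma_W$ moves at most a uniform distance $C_1$.

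Suppose that $d_{\mathcal T}(Y_i,Y)\le1$. Then along the path from $X_i$ to $X_{i-1}$, the surface $\sigma_W(X_t)$ stays within $1+C_1$ of $Y$. Its shortest curves therefore stay near $v_0$, while those of $X_t$ stay near $v_i$. So $j_W\ge i-C$ along this path, and (5.1) gives
$$d_{\mathcal T}(Y_{i-1},Y_i)\le C_2e^{-c_0i/2}.$$

Choose a uniform integer $R$ with $\sum_{i>R}C_2e^{-c_0i/2}\le1$. Descending induction from $Y_m=Y$ shows that $d_{\mathcal T}(Y_i,Y)\le1$ for all $i\ge\min(m,R)$. Hence
$$d_{\mathcal T}(Y_0,Y)\le 1+RC_1 .$$

Now regard $Y\in\mathcal T(W)$ as a point of $\mathcal S$. Its shortest curve is $v_0$, so by Step 1 it is joined to $X_0$ by a path of bounded cost. Thus $\sigma_W(Y)$ is a bounded distance from $Y_0$, and so
$$d_{\mathcal T}(\sigma_W(Y),Y)\le C_3 .$$
By Theorem 2.3, $\sigma_W$ has a unique fixed point $Z$ in $\mathcal T(W)$, and $d_{\mathcal T}(Y,Z)\le C_3/(1-\lambda)$.

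*Step 3: Summing the costs.* There is a curve $b$ in $W$ such that
$$j_W(X)\ge d_W(X,b)-C\qquad\text{for all }X\in\mathcal S .$$
For a framed slice this is Corollary 2.7. For an acylindrical slice it follows from Step 2, with $b$ a shortest curve on $Z$.

Given $X\in\mathcal S_v$, take a geodesic $b=v_0,\dots,v_m=v$. Join successive loci $\mathcal S_{v_i}$ as in Step 1, with parameter $\kappa/2$. Along the $i$-th path we have $j_W\ge i-C$. By (5.1), the total $\kappa$-cost is at most $C(\kappa)\sum_ie^{-\kappa i/2}$. So every point of $\mathcal S$ is joined to $\mathcal S_b$ at bounded cost. By Step 1, so are any two points of $\mathcal S_b$. ∎

### 5.2. Proof of Theorems 1.1 and 1.2

Each component of $F$ is isolated at every point of $\overline{\mathcal T}(F)$, and the number of components is bounded. Changing one component at a time, Proposition 5.1 joins any two points of $\overline{\mathcal T}(F)$ by boundedly many paths with bounded $\operatorname{cost}_{c_0}$.

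If $(M,P)$ is acylindrical, then Theorem 4.1(1) and Lemma 4.3 show that $\sigma(\overline{\mathcal T}(F))$ has bounded Teichmüller diameter.

In general, let $\alpha$ be as in Theorem 1.1. Define
$$f_\alpha(X)=\log\max\{1,\ell_{\sigma(X)}(\alpha)\}\ \text{ in case (1)},\qquad f_\alpha(X)=\log\ell_{\sigma(X)}(\alpha)\ \text{ in case (2)}.$$
These functions are finite, because the nodes of $\sigma(X)$ are window curves. By Theorem 4.1(2) and Lemma 4.3, $f_\alpha$ has bounded oscillation on $\overline{\mathcal T}(F)$, with a bound independent of $\alpha$.

It remains to evaluate $f_\alpha$ at one point. Let $\tau_*$ consist of the non-peripheral ends of the frontier annuli of the characteristic submanifold. All of them are cutting curves. The components of $M_{\tau_*}$ are interval bundles and the acylindrical pieces. Choose $X_*\in\mathcal T_{\tau_*}$ so that each acylindrical piece has totally geodesic boundary.

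Then $\sigma(X_*)$ has a node at each curve of $\tau_*$, and it equals $Z_W$ on each non-annular component $W$ of $\partial_{nw}(M,P)$. So $f_\alpha(X_*)=0$ in case (1), and $f_\alpha(X_*)=\log\ell_{Z_W}(\alpha)$ in case (2). This proves both theorems for geometrically finite $\rho$.

Finally, let $\rho\in AH_0(M,P)$ be arbitrary, with parabolic locus $\tau$. By the density theorem ([BCM], [Oh]), $\rho$ is an algebraic limit of representations $\rho_{X_k}$ with $X_k\in\mathcal T_\tau$. This sequence is type-preserving, and $\sigma(X_k)$ has the same nodes as $\sigma(\rho)$. If $\alpha$ is one of these nodes or is peripheral in $F$, there is nothing to prove.

Otherwise, by [BBCM], $\alpha$ lies in a geometrically finite component $D/\rho(\pi_1U)$ of $\sigma(\rho)$. Here $D$ is a component of $\Omega(\rho(\pi_1S))$ for a component $S$ of $F$. Anderson–Canary [AC] proved that limit sets converge along a type-preserving algebraically convergent sequence whose limit has nonempty domain of discontinuity. So there are components $D_k$ of $\Omega(\rho_{X_k}(\pi_1S))$ converging to $D$ in the sense of Carathéodory.

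For large $k$ these are invariant under $\pi_1U$ and are oriented as bottom components. Their Riemann maps converge, so $\sigma(X_k)|_U\to\sigma(\rho)|_U$. The bounds of Theorem 1.1 therefore pass to the limit. In the acylindrical case the same argument applies with $U=S$ for every $S$, and so the bound of Theorem 1.2 passes to the limit as well. ∎
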